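# The Schur property is not a Lipschitz invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable Banach space $Y$ with the Schur property that is Lipschitz isomorphic to $Y\oplus c_0(\ell_2)$. The distortion can be made arbitrarily close to one by choosing the norm on the sum. Every separable metric space embeds in $Y$ with distortion arbitrarily close to one. Every bounded subset of $\ell_2$ embeds in $Y$ isometrically, which answers two questions of Dutrieux and Lancien. The method is to define norms on the free space of a metric space by small families of Lipschitz functions, following Melleray, Petrov and Vershik.

## 1. Introduction

All Banach spaces are real. A *Schur space* is a Banach space in which weakly null sequences are norm null. Such a space contains neither $c_0$ nor any infinite-dimensional reflexive space. We ask whether a space Lipschitz isomorphic to a Schur space must be a Schur space, and which metric spaces embed in Schur spaces.

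### Previous results

Godefroy and Kalton [GK] proved that if a separable Banach space embeds isometrically in a Banach space $Y$, then it embeds in $Y$ linearly and isometrically. So the Schur property passes to isometrically embedded Banach spaces.

The property is not preserved by uniform homeomorphisms (Kalton [K1]). Sarı [S] found a coarse Lipschitz embedding of $c_0$ in a separable dual space. Neither construction is bi-Lipschitz at small distances.

In the Lipschitz category, the strongest results we know date from 2026.

- OpenAI [O1] constructed separable Lipschitz isomorphic spaces of which exactly one contains $c_0(\ell_2)$.
- Such pairs exist with distortion $1+\varepsilon$. See Tanaka [T], who uses them to obtain nonisomorphic spaces at Lipschitz distance one.
- OpenAI [O2] constructed a separable space $Z$ that does not contain $c_0$ and is Lipschitz isomorphic to $Z\oplus c_0$. This solves [K2, Problem 2]. By Aharoni's theorem [A], every separable metric space embeds bi-Lipschitzly in $Z$.

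Each of these theorems excludes one specified subspace. To our knowledge it remained open whether the Schur property is a Lipschitz invariant, and even whether $c_0$ or $\ell_2$ embeds bi-Lipschitzly in a Schur space.

### New results

Let $E$ be a Banach space with a normalized $1$-unconditional basis. Assume that $E$ is $p$-convex for some $p\in(1,2]$, that is,
$$\Big\|\big(\textstyle\sum_i|y_i|^p\big)^{1/p}\Big\|\le C_E\big(\sum_i\|y_i\|^p\big)^{1/p}.$$
Examples are $c_0$, the spaces $\ell_r$ and, after renorming, the spaces $L_r[0,1]$, for $1<r<\infty$. Let $E(\ell_2)$ be the $E$-sum of copies of $\ell_2$. It contains $1$-complemented copies of $E$ and of $\ell_2$.

**Theorem A.** *Let $V=E(\ell_2)$. There is a separable Schur space $Y$ with the following property. For every $\varepsilon>0$ there are a norm on $Y\oplus V$, extending the norms of the summands and making both projections contractive, and a bijection $\Phi:Y\oplus V\to Y$ such that*
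$$(1-\varepsilon)\|x-x'\|\le\|\Phi x-\Phi x'\|\le(1+\varepsilon)\|x-x'\|.$$

Thus the Schur property, the Dunford–Pettis property and weak sequential completeness all fail to be Lipschitz invariants of separable spaces.

**Theorem B.** *There is a separable Schur space in which every separable metric space embeds with distortion at most $1+\varepsilon$, for every $\varepsilon>0$.*

By [GK], one cannot take $\varepsilon=0$. Theorem B shows that the almost isometric version of the Godefroy–Kalton theorem fails for every separable space without the Schur property. For comparison, the optimal universal distortion for the target $c_0$ is $2$ [KL].

**Theorem C.** *There is a separable Schur space in which every bounded subset of $\ell_2$ embeds isometrically.*

Dutrieux and Lancien call $A\subset X$ *isometrically representing* if every Banach space containing $A$ isometrically contains $X$ isometrically. They ask whether the unit ball is always representing, and whether every separable $X$ has a compact representing subset [DL, Section 4, Questions 1 and 2]. They prove positive results for $C[0,1]$, $c_0$, $\ell_1$ and finite-dimensional polyhedral spaces. By Theorem C and [GK], both answers are negative for $X=\ell_2$.

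The Schur property is stable under $\ell_1$-sums. Hence, for a given $E$, one space serves in all three theorems.

### The method

Let $\operatorname{Mol}(M)$ be the space of finitely supported measures of total mass zero on a metric space $M$. Melleray, Petrov and Vershik [MPV] describe the isometric embeddings of $M$ in Banach spaces through the seminorms
$$N_{\mathcal L}(\mu)=\sup_{f\in\mathcal L}|\langle f,\mu\rangle|,$$
where $\mathcal L$ is a set of $1$-Lipschitz functions that recovers all distances. The largest such seminorm is the Kantorovich–Rubinstein norm $\|\cdot\|_{KR}$, obtained from all $1$-Lipschitz functions. They characterize the spaces for which recovering all distances forces $N_{\mathcal L}=\|\cdot\|_{KR}$. The Urysohn space is one of them, as Holmes [H] first showed.

We use this description in the opposite direction. A little slack allows $\mathcal L$ to be *thin*, in the sense of Section 2. All three theorems then rest on the following one.

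**Theorem D.** *Let $M$ be a complete separable metric space and $\mathcal L$ a thin family of $1$-Lipschitz functions on $M$. There is a seminorm $N$ on $\operatorname{Mol}(M)$ with*
$$N_{\mathcal L}\le N\le\|\cdot\|_{KR}$$
*such that the completion $Y_N$ of $\operatorname{Mol}(M)/\ker N$ is a separable Schur space.*

The gliding humps in its proof are modelled on those of [K1] and on the compact reduction of [ANPP]. Theorem A also uses ideas from [O1, O2]: slowly varying localized directions, a shift along those directions, and the lifting of a correction term. A coordinate recursion for proving surjectivity appears in [T]. We prove everything we need from these sources.

## 2. Thin families and rounding

Let $M$ be complete and separable, with a dense sequence $(a_m)_{m\ge1}$ and base point $o=a_1$. Balls $B(x,r)$ are open. Put
$$\|f\|_L=\max(|f(o)|,\operatorname{Lip}f),\qquad \delta(x)=\delta_x-\delta_o.$$
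A *family* is a nonempty $\|\cdot\|_L$-bounded set of real functions on $M$.

**Definition.**

1. A set of functions is *finite-dimensional near $x$* if its restrictions to some neighbourhood of $x$ span a finite-dimensional space. It is *locally finite-dimensional* if this holds at every $x$.
2. A set of functions is *sparse* if each sequence in it has a subsequence that is finite-dimensional near all but countably many points.
3. A family $\mathcal L$ is *thin* if for every $\varepsilon>0$ there is a sparse family $\mathcal S$ such that each $f\in\mathcal L$ satisfies $\operatorname{Lip}(f-g)\le\varepsilon$ for some $g\in\mathcal S$.

Sparseness and thinness pass to subsets, scalar multiples, finite unions and finite sums.

**Lemma 1.** *Let $\mathcal D_1,\mathcal D_2,\dots$ be locally finite-dimensional sets. Suppose that each $f\in\mathcal S$ is assigned subsets $A_1(f)\supset A_2(f)\supset\cdots$ of $M$ such that $f$ agrees outside $A_J(f)$ with a member of $\mathcal D_J$. Call $x$ persistent for a sequence $(f_n)$ if*
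$$d(x,A_J(f_n))\to0\quad\text{for every }J,$$
*where $d(x,\emptyset)=\infty$. If there is $k$ such that no sequence in $\mathcal S$ has more than $k$ persistent points, then $\mathcal S$ is sparse.*

*Proof.* Given a sequence, choose a subsequence $(f_n)$ with the largest possible number of persistent points. Let $x$ be any other point. Then $\liminf_n d(x,A_J(f_n))>0$ for some $J$, since otherwise a diagonal subsequence would make $x$ persistent too. So on some neighbourhood of $x$, all but finitely many $f_n$ agree with members of $\mathcal D_J$. ∎

The next lemma discretizes Lipschitz functions without increasing their Lipschitz constants. As in Aharoni's embedding, earlier points of the dense sequence take priority.

**Lemma 2.** *Let $r>0$. To each $1$-Lipschitz function $f$ one can assign a $1$-Lipschitz function $f^{[r]}$ such that:*

- *$|f^{[r]}-f|\le2r$;*
- *the restriction of $f^{[r]}$ to $B(a_m,r)$ is determined by the integers $\lfloor f(a_l)/r\rfloor$, $l\le m$;*
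- *$f^{[r]}$ is constant on $B(o,r)$.*

*Proof.* Put $c_l=r\lfloor f(a_l)/r\rfloor$. Let $\Pi_l^x$ be the nearest point map of $\mathbb R$ onto the closed interval with centre $c_l$ and radius $(d(x,a_l)-r)_+$. Then
$$|\Pi_l^xt-\Pi_l^yt'|\le\max(d(x,y),|t-t'|).$$
So $f_k(x)=\Pi_1^x\Pi_2^x\cdots\Pi_k^x0$ is $1$-Lipschitz.

If $x\in B(a_m,r)$, then $\Pi_m^x\equiv c_m$, and hence
$$f_k(x)=\Pi_1^x\cdots\Pi_{m-1}^xc_m\qquad(k\ge m).$$
Thus $f^{[r]}=\lim_k f_k$ exists and has the last two properties.

Since $|c_l-f(x)|\le r+d(x,a_l)$, the range of $\Pi_l^x$ meets $I=[f(x)-2r,f(x)+2r]$. Therefore $\Pi_l^x(I)\subset I$ for every $l$. As $c_m\in I$, the first property follows. ∎

In particular, the roundings of a uniformly bounded set of $1$-Lipschitz functions have only finitely many restrictions to each ball $B(a_m,r)$.

For nonempty $A\subset M$ and $r>0$, put $u=\min(d(\cdot,A),2r)$ and
$$\chi_{A,r}=\min\Big(1,\big(\tfrac72-\tfrac2r\,u^{[r/8]}\big)_+\Big).$$
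This function is $[0,1]$-valued and $(2/r)$-Lipschitz. It equals $1$ where $d(\cdot,A)\le r$ and $0$ where $d(\cdot,A)\ge2r$. For fixed $r$, **the set of all $\chi_{A,r}$ is locally finite-dimensional**.

We write $\chi_{z,r}$ for $\chi_{\{z\},r}$. If $g(z)=0$, the product rule gives $\operatorname{Lip}(\chi_{z,r}g)\le5\operatorname{Lip}g$. Hence, for all $r,r'>0$,
$$\operatorname{Lip}\big(\chi_{z,r'}(1-\chi_{z,r})g\big)\le30\operatorname{Lip}g.\tag{1}$$

## 3. Proof of Theorem D

Say that a collection $\mathscr C$ of families *controls* a family $\mathcal L$ if $N_{\mathcal L}(\mu_n)\to0$ for every sequence $(\mu_n)$ in $\operatorname{Mol}(M)$ satisfying
$$\sup_nN_{\mathcal F}(\mu_n)<\infty\quad\text{and}\quad\langle f,\mu_n\rangle\to0\qquad(f\in\mathcal F\in\mathscr C).\tag{2}$$

**Proposition 3.** *Every sparse family $\mathcal S$ is controlled by a countable collection of sparse families.*

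*Proof.* We may assume $0\in\mathcal S$. Put $\mathcal G=\mathcal S-\mathcal S$.

**The controlling families.** Let $\mathcal A_k$ consist of the products of at most $k$ factors of the form $\chi_{A,2^i}$ or $1-\chi_{A,2^i}$, with $|i|\le k$. The empty product is allowed. Each $\mathcal A_k$ is locally finite-dimensional.

Let $\mathcal H_k$ consist of the sums of at most $k$ functions $\psi\cdot(g-c)$, with $\psi\in\mathcal A_k$, $g\in\mathcal G$ and $c\in\mathbb R$. Each $\mathcal H_k$ is sparse. Define two sequences of families.

- $\mathcal T_k$ consists of the $f$ with $\|f\|_L\le k$ that, for every $m\ge1$, agree on $B(a_m,2^{-k})$ with a member of $\mathcal H_{k+m}$.
- $\mathcal P_k$ consists of the $f$ with $\|f\|_L\le k$ that have a centre $z\in B(o,k)$ with this property: for every $m\ge1$, $f$ agrees on $\{2^{-m}<d(\cdot,z)<2^m\}$ with a member of $\mathcal H_{k+m}$.

These families are sparse. Indeed, given a sequence in one of them, pass to a diagonal subsequence so that, for every $m$, the corresponding members of $\mathcal H_{k+m}$ are finite-dimensional near all but countably many points. This suffices for $\mathcal T_k$.

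For $\mathcal P_k$, arrange also that the centres either converge or have no cluster point. Every point other than their possible limit then has a neighbourhood which, for some fixed $m$, lies in the $m$-th annulus for all large $n$. This proves sparseness.

Let $\mathcal A$ be the set of members of $\bigcup_k\mathcal A_k$ with bounded support. For each $\psi\in\mathcal A$, the set $\mathcal G\cup\psi\mathcal G\cup\{\psi\}$ lies in some $\mathcal T_k$.

**Setting up a contradiction.** Suppose that $(\mu_n)$ satisfies (2) for all $\mathcal T_k$ and $\mathcal P_k$, but $N_{\mathcal S}(\mu_n)\not\to0$. After passing to subsequences, there are $c>0$ and $f_n\in\mathcal S$ such that:

- $|\langle f_n,\mu_n\rangle|\ge2c$ and $|\langle f_{n-1},\mu_n\rangle|\le c$;
- $(f_n)$ converges pointwise;
- $(f_n)$ is finite-dimensional near all but countably many points.

Then $g_n=f_n-f_{n-1}\in\mathcal G$ tends to zero pointwise, and $|\langle g_n,\mu_n\rangle|\ge c$. Fix a free ultrafilter $\mathcal U$ and put
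$$\Lambda(\psi)=\lim_{\mathcal U}\langle\psi g_n,\mu_n\rangle\qquad(\psi\in\mathcal A).$$
These limits are finite by (2), and they respect linear relations among members of $\mathcal A$.

We use the following observation three times.

> **(H)** There cannot exist functions $u_i$ with pairwise disjoint sets $\{u_i\ne0\}$, and indices $n_i\to\infty$, such that $\inf_i|\langle u_i,\mu_{n_i}\rangle|>0$ and every subsum of $\sum u_i$ lies in $\bigcup_k(\mathcal T_k\cup\mathcal P_k)$.

To see this, note that $\langle u_i,\mu_n\rangle\to0$ for each $i$, and that for each $n$ only finitely many $u_i$ are nonzero on $\operatorname{supp}\mu_n$. The sum $u$ over a sufficiently lacunary set of indices therefore satisfies $\langle u,\mu_n\rangle\not\to0$. This contradicts (2).

We also note that a sum of $C$-Lipschitz functions with pairwise disjoint sets $\{u_i\neq0\}$ is $2C$-Lipschitz.

**Step 1: $\Lambda\neq0$.** Suppose that $\Lambda=0$. Put $\chi_j=\chi_{o,2^j}$ and $\tilde g_n=g_n-g_n(o)$. For each $j\ge1$ we have $\lim_{\mathcal U}\langle\chi_j\tilde g_n,\mu_n\rangle=0$. So there are arbitrarily large $n$ with
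$$|\langle(1-\chi_j)\tilde g_n,\mu_n\rangle|>c/2.$$
Choose $j'>j$ with $\chi_{j'}=1$ on $\operatorname{supp}\mu_n$, and put $u=\chi_{j'}(1-\chi_j)\tilde g_n$. Then $|\langle u,\mu_n\rangle|>c/2$.

Repeat with $j'+1$ in place of $j$ and a larger $n$, and continue. The resulting functions $u_i$ live on disjoint annuli and are uniformly Lipschitz by (1). On $B(o,2^m)$ only the terms with $j<m$ survive, and $\chi_{j'}$ can be replaced there by $1$ when $j'\ge m$. So all subsums lie in one $\mathcal P_k$, contrary to (H).

**Step 2: $\Lambda$ has a nonempty support.** Let $\Lambda(\psi)\neq0$, let $r=2^{-j}$, and put $F_m=\{a_1,\dots,a_m\}$. We claim that $\Lambda(\psi\chi_{F_m,r})\ne0$ for some $m$.

Otherwise, for every $m$ there are arbitrarily large $n$ with
$$|\langle\psi(1-\chi_{F_m,r})g_n,\mu_n\rangle|>|\Lambda(\psi)|/2.$$
Choose $m'>m$ with $\chi_{F_{m'},r/2}=1$ on $\operatorname{supp}\mu_n$, and put
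$$u=\psi\,\chi_{F_{m'},r/2}\,(1-\chi_{F_m,r})\,g_n.$$
This function vanishes unless $d(\cdot,F_{m'})<r<d(\cdot,F_m)$.

Repeat with $m'$ in place of $m$, and continue. We obtain uniformly bounded, uniformly Lipschitz functions $u_i$ that live on disjoint sets. For each $l$, fewer than $l$ of them are nonzero on $B(a_l,r)$. So all subsums lie in one $\mathcal T_k$, contrary to (H). The claim is proved.

Now use the identity
$$\chi_{F_m,r}=\sum_{l\le m}\chi_{F_m,r}\,\chi_{a_l,2r}\prod_{i<l}(1-\chi_{a_i,2r}).$$
It gives $\varphi\in\mathcal A$, with support of diameter at most $8r$, such that $\Lambda(\psi\varphi)\ne0$.

Let $Z$ be the closed set of points every neighbourhood of which contains the support of some $\psi'\in\mathcal A$ with $\Lambda(\psi')\neq0$. Iterating the preceding construction with $r\to0$ gives nested closed supports whose diameters tend to zero. By completeness,
$$\Lambda(\psi)\ne0\quad\Longrightarrow\quad Z\cap\operatorname{supp}\psi\ne\emptyset.\tag{3}$$
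In particular, $Z\neq\emptyset$ by Step 1.

**Step 3: $Z$ is countable.** Suppose that the restrictions of the $g_n$ to an open set $O$ span a finite-dimensional space, and that $\operatorname{supp}\psi\subset O$. Expand the functions $\psi g_n$ in a finite basis chosen among them. The coefficients tend to zero, since $\psi g_n\to0$ pointwise. So $\Lambda(\psi)=0$, and $O\cap Z=\emptyset$. Thus $Z$ is countable.

**Step 4: an isolated point is impossible.** By Baire's theorem, $Z$ has an isolated point $z$. Choose $\psi$ with $\Lambda(\psi)\neq0$ and $Z\cap\operatorname{supp}\psi=\{z\}$. Put $\chi_j=\chi_{z,2^{-j}}$ and $\tilde g_n=g_n-g_n(z)$.

By (3), $\Lambda(\psi\chi_j)=\Lambda(\psi)$ for every $j\ge1$. So there are arbitrarily large $n$ with
$$|\langle\psi\chi_j\tilde g_n,\mu_n\rangle|>|\Lambda(\psi)|/2.$$
Choose $j'>j$ so that $\chi_{j'}$ vanishes on $\operatorname{supp}\mu_n\setminus\{z\}$, and put $u=\psi\chi_j(1-\chi_{j'})\tilde g_n$. Since $\tilde g_n(z)=0$, the pairing with $\mu_n$ is unchanged.

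Repeat with $j'+1$ in place of $j$, and continue. The resulting functions live on disjoint annuli. They are uniformly Lipschitz by (1), applied to $\psi\tilde g_n$. Where $d(\cdot,z)>2^{-m}$, only the terms with $j\le m$ survive, and $1-\chi_{j'}$ can be replaced by $1$ when $j'>m$. So all subsums lie in one $\mathcal P_k$. This contradicts (H) and finishes the proof. ∎

**Corollary 4.** *Every thin family $\mathcal L$ is controlled by a countable collection of thin families.*

*Proof.* Choose sparse families $\mathcal S_k$ that approximate $\mathcal L$ within $4^{-k}$. Put
$$\mathcal R_k=\{h-h(o):h\in\mathcal L-\mathcal S_k,\ \operatorname{Lip}h\le4^{-k}\},\qquad\mathcal R=\bigcup_k2^k\mathcal R_k.$$
Each $\mathcal R_k$ is thin, and the members of $2^k\mathcal R_k$ are $2^{-k}$-Lipschitz. So $\mathcal R$ is thin. Moreover,
$$N_{\mathcal L}\le N_{\mathcal S_k}+2^{-k}N_{\mathcal R}.$$
Hence $\mathcal R$, together with the collections controlling the $\mathcal S_k$, controls $\mathcal L$. ∎

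*Proof of Theorem D.* Apply Corollary 4 to $\mathcal L$, then to each family obtained, and so on. This gives a countable collection $(\mathcal L_i)_{i\ge1}$ of thin families that contains $\mathcal L$ and controls each of its own members. After rescaling, all these families consist of $1$-Lipschitz functions. Put
$$N=\sum_{i\ge1}2^{-i}N_{\mathcal L\cup\mathcal L_i}.$$
Then $N_{\mathcal L}\le N\le\|\cdot\|_{KR}$. The map $\delta:M\to Y_N$ is $1$-Lipschitz and its range has dense span, so $Y_N$ is separable. By construction, $Y_N$ is a subspace of the $\ell_1$-sum of the completions for the seminorms $2^{-i}N_{\mathcal L\cup\mathcal L_i}$.

Let $(\mu_n)$ be weakly null in $Y_N$. By approximation we may assume $\mu_n\in\operatorname{Mol}(M)$. Condition (2) holds for every $\mathcal L_i$. Hence $N_{\mathcal L\cup\mathcal L_i}(\mu_n)\to0$ for every $i$.

A weakly null sequence in an $\ell_1$-sum whose coordinates are norm null is itself norm null. Otherwise a subsequence would be a small perturbation of a seminormalized block sequence, and hence equivalent to the basis of $\ell_1$. Thus $N(\mu_n)\to0$. ∎

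## 4. Proof of Theorem B

Let $M=C[0,1]$, which contains every separable metric space isometrically. Fix $0<\varepsilon<1/8$. For $z\in M$ and $j\in\mathbb Z$ put
$$u_{z,j}=(2^j-d(\cdot,z))_+,\qquad f_{z,j}=\big(u_{z,j}^{[\varepsilon2^j]}-2\varepsilon2^j\big)_+.$$
These functions are $1$-Lipschitz and satisfy $u_{z,j}-4\varepsilon2^j\le f_{z,j}\le u_{z,j}$. Let $\mathcal L$ consist of all functions $f_{z,j}-f_{z,j}(o)$.

For fixed $j$, these functions form a locally finite-dimensional set by Lemma 2. They also vanish on $B(o,\varepsilon2^j)$, which contains any given bounded set once $j$ is large. So those with $j\ge-J$, together with the constants, form a locally finite-dimensional set $\mathcal D_J$.

Apply Lemma 1 with $A_J=B(z,2^j)$ if $j<-J$, and $A_J=\emptyset$ otherwise. These sets have diameter at most $2^{-J}$, so a sequence has at most one persistent point. Thus $\mathcal L$ is sparse.

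If $2^{j-1}<d(x,y)\le2^j$, then
$$f_{x,j}(x)-f_{x,j}(y)\ge d(x,y)-4\varepsilon2^j\ge(1-8\varepsilon)d(x,y).$$
Theorem D therefore gives a separable Schur space in which
$$(1-8\varepsilon)d(x,y)\le\|\delta(x)-\delta(y)\|\le d(x,y).$$
Take the $\ell_1$-sum of these spaces along a sequence $\varepsilon\to0$. ∎

## 5. Proof of Theorem C

Let $M$ be the closed unit ball of $\ell_2$. Write $|\cdot|$ for the norm and $P_j$ for the projection on the first $j$ coordinates.

**Lemma 5.** *For $j\ge1$ and $0<\eta<1$ there is a $(1+\eta)$-Lipschitz map $\theta:M\to M$ such that $|\theta x-x|\le\eta$ and $P_j\theta x=P_jx$ for all $x$, and each point has a neighbourhood whose image spans a finite-dimensional space.*

*Proof.* Put $t_n(x)=(\sum_{m\ge n}x_m^2)^{1/2}$. For large $L$, let $\gamma(t)$ equal $0$ on $[0,\eta e^{-L}]$, equal $1$ on $[\eta,\infty)$, and equal $1+L^{-1}\log(t/\eta)$ in between. Define
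$$(\theta x)_n=x_n\quad(n\le j),\qquad(\theta x)_n=\gamma(t_n(x))\,x_n\quad(n>j).$$
The functions $t_n$ are $1$-Lipschitz and decrease pointwise to zero. This gives every assertion except the Lipschitz bound.

By coordinatewise continuity, it suffices to prove that bound for finitely supported vectors. Let $\Omega(t)=1/(L\max(t,\eta e^{-L}))$ for $t\le\eta$, and $\Omega(t)=0$ for $t>\eta$. This is a nonincreasing majorant of $|\gamma'|$. Along a unit-speed segment, the speed of $\theta x$ is almost everywhere at most
$$1+\Big(\sum_n(t_n^2-t_{n+1}^2)\,\Omega(t_n)^2\Big)^{1/2}\le1+\Big(\int_0^\eta2t\,\Omega(t)^2\,dt\Big)^{1/2}=1+\Big(\frac1{L^2}+\frac2L\Big)^{1/2}.$$
Choose $L$ large enough. ∎

Put $r_j=4^{-j}$ and $\eta_j=10^{-4}r_j^3$. Let $\theta_j$ be the map given by Lemma 5 for $j$ and $\eta_j$.

**A norming function for each line.** Let $\ell$ be a line meeting $M$, with unit direction $u$. Put
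$$t(x)=\langle x,u\rangle,\qquad\rho(x)=d(x,\ell),\qquad F=t\,(1-\rho^2/8).$$
Then $F$ is a polynomial of degree at most three. On $M$ we have $|t|\le1$ and $\rho\le2$, and
$$|\nabla F|^2=(1-\rho^2/8)^2+t^2\rho^2/16\le1-\rho^2/8.$$
Also $|\nabla F-u|\le\rho^2/8+\rho/4$. Hence, on $M$,
$$|\nabla F|\le1-\rho^2/16,\qquad|\nabla F-u|\le\rho/2.\tag{4}$$

Let $\chi_j=\chi_{A,r_j}$ with $A=\{x\in M:\rho(x)\le r_j\}$. It equals $1$ where $\rho\le r_j$ and $0$ where $\rho\ge3r_j$. Define
$$f_{\ell,J}=F\circ\theta_1+\sum_{j=1}^{J-1}\chi_j\,(F\circ\theta_{j+1}-F\circ\theta_j),\qquad f_\ell=\lim_Jf_{\ell,J}.$$
The $j$-th summand is bounded by $2\eta_j$, so the convergence is uniform. On $\ell\cap M$ we have $f_\ell=F=t$.

Write $\operatorname{lip}f(x)=\limsup_{y\to x}|f(y)-f(x)|/|y-x|$. The relatively open sets
$$O_1=\{\rho>\tfrac34r_1\},\qquad O_j=\{\tfrac34r_j<\rho<4r_j\}\quad(j\ge2)$$
cover $M\setminus\ell$. On $O_j$,
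$$f_\ell=(1-\chi_j)\,F\circ\theta_j+\chi_j\,F\circ\theta_{j+1},\tag{5}$$
and both $\rho\circ\theta_j$ and $\rho\circ\theta_{j+1}$ are at least $r_j/2$. By (4), on $O_j$,
$$\operatorname{lip}f_\ell\le(1+\eta_j)(1-r_j^2/64)+4\eta_j/r_j\le1.$$
A segment not contained in $\ell$ meets $\ell$ at most once. It follows that $f_\ell$ is $1$-Lipschitz on $M$.

Let $\mathcal L$ be the family of all $f_\ell$. Any two points of $M$ lie on a line, so $N_{\mathcal L}(\delta_x-\delta_y)=|x-y|$.

**The family $\mathcal L$ is thin.** Fix $\varepsilon>0$. Let $J=J(\ell)$ be the least positive integer with $r_J\le\varepsilon$ and $|u-P_Ju|\le\varepsilon$. The difference $f_\ell-f_{\ell,J}$ vanishes where $\rho>3r_J$.

Consider a point with $0<\rho\le3r_J$. For $i\ge J$ we have
$$F(\theta_ix)-t(x)=(F-t)(\theta_ix)+\langle\theta_ix-x,\,u-P_Ju\rangle.$$
So (4) gives $\operatorname{lip}(F\circ\theta_i-t)\le4\varepsilon+3\varepsilon$ at this point. Near the point, $f_{\ell,J}=F\circ\theta_J$, and (5) holds for some $j\ge J$. Hence
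$$\operatorname{lip}(f_\ell-f_{\ell,J})\le14\varepsilon+4\eta_j/r_j\le15\varepsilon.$$
By the segment argument and continuity, $\operatorname{Lip}(f_\ell-f_{\ell,J})\le15\varepsilon$.

It remains to show that the family of all $f_{\ell,J(\ell)}$ is sparse. The set $\mathcal D_k$ of all $f_{\ell,J}$ with $J\le k$ is locally finite-dimensional. This follows from the corresponding property of the cutoffs, from Lemma 5, and from the bound on the degree of $F$.

Apply Lemma 1 with $A_k=\{\rho\le3r_k\}$ if $k<J(\ell)$, and $A_k=\emptyset$ otherwise. Suppose that a sequence of lines $\ell_n$ has two persistent points $x\ne y$. Then $J(\ell_n)\to\infty$, and both $d(x,\ell_n)$ and $d(y,\ell_n)$ tend to zero. So, up to sign, the directions of $\ell_n$ converge in norm to $(x-y)/|x-y|$. This forces $J(\ell_n)$ to be bounded, a contradiction.

Thus $\mathcal L$ is thin, and Theorem D embeds $M$ isometrically in a separable Schur space. By scaling, every bounded subset of $\ell_2$ embeds isometrically in the same space. ∎

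## 6. Proof of Theorem A

### 6.1. Notation

Let $(e_k)$ be the basis of $E$. Partition $\mathbb N$ into infinite sets $I_k$. For a separable Hilbert space $H'$, let $V(H')$ be the space of sequences $x=(x_n)$ in $H'$ such that
$$[x]:=\sum_k\Big(\sum_{n\in I_k}|x_n|^2\Big)^{1/2}e_k\in E,\qquad\|x\|:=\|[x]\|_E.$$
Then $V=V(\mathbb R)$, and finitely supported sequences are dense in $V(H')$.

Fix an orthonormal basis of $H'$. If $y_1,\dots,y_m$ are supported on disjoint sets of scalar coordinates, then $[\sum y_i]=(\sum[y_i]^2)^{1/2}\le(\sum[y_i]^p)^{1/p}$. Hence
$$\Big\|\sum y_i\Big\|\le C_E\Big(\sum\|y_i\|^p\Big)^{1/p}.\tag{6}$$

Put
$$H=\bigoplus_{j\ge0}\ell_2(\mathbb Z^j),\qquad U=V(H),\qquad M=V(\mathbb R\oplus_2H)=V\oplus U,$$
where $H$ is a Hilbert sum and $\mathbb Z^0$ is a single point. The base point of $M$ is $0$. Let $M_m=\{x\in M:x_n=0\text{ for }n>m\}$.

Enumerate the scalar coordinate functionals of $M$ as $\lambda_1,\lambda_2,\dots$ so that $\lambda_i(x)$ depends only on $x_1,\dots,x_i$. They have norm one and separate points. Fix $0<\varepsilon<10^{-3}$.

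### 6.2. A nonlinear exchange

Let $\kappa(t)=\cos(\pi t/2)$ for $|t|\le1$, and $\kappa(t)=0$ otherwise. The curve $t\mapsto(\kappa(t-a))_{a\in\mathbb Z}$ lies in the unit sphere of $\ell_2(\mathbb Z)$ and is $2$-Lipschitz. Consequently
$$\zeta_j(x)=\Big(\prod_{i\le j}\kappa(j\lambda_i(x)-a_i)\Big)_{a\in\mathbb Z^j}$$
is a unit vector in the $j$-th summand of $H$, and $\operatorname{Lip}\zeta_j\le2j^2$.

Let $L$ be a large integer. Define
$$t_n(x)=2^{-n}+\|(0,\dots,0,x_n,x_{n+1},\dots)\|,\qquad
\omega(t)=\begin{cases}\log\dfrac{\log_2(1/t)}{L},&0<t\le2^{-L},\\[2pt]0,&t>2^{-L},\end{cases}$$
and
$$\nu_n(x)=\sum_{j\ge0}\kappa\big(\omega(t_n(x))-j\big)\,\zeta_j(x).$$
Each $\nu_n(x)$ is a unit vector. Since $\omega(t_n(x))\le n-1$, only indices $j<n$ occur. So $\nu_n(x)$ depends only on $x_1,\dots,x_{n-1}$ and on the lengths $|x_1|,|x_2|,\dots$.

For a unit vector $\nu\in H$, let $R_\nu$ be the orthogonal reflection of $\mathbb R\oplus_2H$ that exchanges $(1,0)$ and $(0,\nu)$:
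$$R_\nu(w,s)=\big(\langle s,\nu\rangle,\ s+(w-\langle s,\nu\rangle)\nu\big).$$
We have $\|R_\nu-R_{\nu'}\|\le3|\nu-\nu'|$. Let $R_x$ be the linear involution of $M$ that acts by $R_{\nu_n(x)}$ in block $n$, and put
$$G(x)=R_xx.$$

The map $G$ preserves every length $|x_n|$. So the equation $G(x)=y$ determines all $t_n(x)$, and it is then solved uniquely by the recursion $x_n=R_{\nu_n(x)}y_n$. Thus $G$ is a bijection of $M$. Each block of $G$ and of $G^{-1}$ is continuous, and $G$ restricts to a homeomorphism of each $M_m$.

Write $x=(w,s)$ and $G(x)=(b,s')$, with $w,b\in V$ and $s,s'\in U$. The symbol $\Delta$ denotes the difference of the values at two points.

**Lemma 6.** *If $L$ is large enough, then $\operatorname{Lip}G\le1+\varepsilon$ and*
$$\big\|[\Delta G]-[\Delta x]\big\|\le4\varepsilon\|\Delta x\|,\tag{7}$$
$$\|\Delta b\|\le\|\Delta s\|+\varepsilon\|\Delta x\|,\qquad\|\Delta w\|\le\|\Delta s'\|+2\varepsilon\|\Delta G\|.\tag{8}$$

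*Proof.* Fix $x\in M_m$. For $i\in\mathbb Z$ put
$$D_i=\{n\le m:2^{-i-1}<t_n(x)\le2^{-i}\}.$$
Let $y,z\in M_m$ be so close to $x$ that $t_n(y),t_n(z)\in(2^{-i-2},2^{-i+1})$ whenever $n\in D_i$.

If $n\in D_i$ and $i\le L-2$, then $\nu_n(y)=\nu_n(z)$. If $i\ge L-1$, then on this interval $|\omega'|\le C2^i/i$ and $\omega\le\log(i+2)$. Here $C$ denotes absolute constants. It follows that
$$|\nu_n(y)-\nu_n(z)|\le C\,\frac{2^i}{i}\,\|y-z\|\qquad(n\in D_i).$$
The restriction of $z$ to $D_i$ has norm at most $2^{1-i}$. So (6) gives
$$\|(R_y-R_z)z\|\le C\,C_E\Big(\sum_{i\ge L-1}i^{-p}\Big)^{1/p}\|y-z\|\le\frac\varepsilon2\|y-z\|,$$
for a choice of $L$ that does not depend on $x$ or $m$.

Now
$$Gy-Gz-R_x(y-z)=(R_y-R_x)(y-z)+(R_y-R_z)z,$$
and $R_y\to R_x$ in operator norm on $M_m$ as $y\to x$. Hence $G-R_x$ is $\varepsilon$-Lipschitz near $x$ in $M_m$. Since $R_x$ is an isometric involution and $G^{-1}$ is continuous on $M_m$, the map $G^{-1}-R_x$ is $2\varepsilon$-Lipschitz near $G(x)$ in $M_m$.

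The operator $R_x$ preserves $[\,\cdot\,]$, and the $V$-component of $R_x(w,s)$ has norm at most $\|s\|$. Subdivide a segment in $M_m$ into short pieces and add the local estimates. This gives the first inequality in (8), and
$$[\Delta G]\le[\Delta x]+e,\qquad e\ge0,\quad\|e\|\le\varepsilon\|\Delta x\|.$$
The same argument for $G^{-1}$ gives the second inequality in (8), and
$$[\Delta x]\le[\Delta G]+e',\qquad e'\ge0,\quad\|e'\|\le2\varepsilon\|\Delta G\|.$$
This proves the lemma on $\bigcup_mM_m$. Density and blockwise continuity extend it to $M$. ∎

### 6.3. The correction factors through a Schur space

Define $q:M\to U$ by $q(x)=s'-s$, that is,
$$q(x)_n=(w_n-b_n)\,\nu_n(x).$$
Then $q(0)=0$ and $\operatorname{Lip}q\le3$.

**Lemma 7.** *The family $\{\xi\circ q:\xi\in U^*,\ \|\xi\|\le1\}$ is thin.*

*Proof.* Call $\alpha=(j,a)$, with $a\in\mathbb Z^j$, a *cell of level $j$*. Attach to it the closed set
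$$C_\alpha=\{x\in M:|j\lambda_i(x)-a_i|\le1\text{ for all }i\le j\}.$$
A bounded set meets only finitely many $C_\alpha$ of each level. The scalar coordinates of $U$ are indexed by pairs $(n,\alpha)$, and the $(n,\alpha)$-coordinate of $q$ vanishes outside $C_\alpha$. For a set $\mathcal R$ of cells, let $P_{\mathcal R}$ be the contractive projection of $U$ onto the coordinates with $\alpha\in\mathcal R$.

Fix $\eta>0$. Let $\mathcal R(\alpha)$ consist of the cells $\beta$ whose level is at least that of $\alpha$ and for which $C_\beta\cap C_\alpha\ne\emptyset$. Given $\xi$, call $\alpha$ *heavy* if $\|\xi P_{\mathcal R(\alpha)}\|>\eta$, and *light* otherwise. Put
$$g_\xi=\xi\circ P_{\rm heavy}\circ q.$$

*Approximation.* Let $x\in M_m$. On $M_m$ the map $q$ uses only levels below $m$. So near $x$ in $M_m$ it uses only cells $\beta$ with $x\in C_\beta$. The light cells among these, if there are any, all belong to $\mathcal R(\alpha)$, where $\alpha$ is one of them of least level. Hence $\xi\circ q-g_\xi$ is $3\eta$-Lipschitz near $x$ in $M_m$. By subdivision and density, it is $3\eta$-Lipschitz on $M$.

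*Sparseness of the family $\{g_\xi\}$.* Let $q_J$ be the part of $q$ on levels at most $J$. Each point has a bounded neighbourhood on which $\omega(t_n)>J+1$ for all large $n$. On that neighbourhood, $q_J$ uses only finitely many scalar coordinates. So $\mathcal D_J=\{\xi\circ q_J:\xi\in U^*\}$ is locally finite-dimensional.

Let $A_J(g_\xi)$ be the union of the sets $C_\alpha$ over the heavy cells of level greater than $J$. Outside this set, $g_\xi$ agrees with a member of $\mathcal D_J$.

Suppose that $x^1,\dots,x^k$ are distinct persistent points of a sequence of functions $g_\xi$. Choose $J$ so large that
$$\max_{i\le J}|\lambda_i(x^l-x^{l'})|>8/J\qquad(l\ne l').$$
For some $\xi$ in the sequence, each $x^l$ lies within $1/J$ of a set $C_{\alpha_l}$, where $\alpha_l$ is heavy and has level greater than $J$.

For $i\le J$, the functional $\lambda_i$ oscillates by at most $2/J$ on each $C_\beta$ of level greater than $J$. So no such $C_\beta$ meets two of the sets $C_{\alpha_l}$. The sets $\mathcal R(\alpha_l)$ are therefore pairwise disjoint.

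Choose unit vectors $y_l$ supported on $\mathcal R(\alpha_l)$ with $\xi(y_l)>\eta$. By (6), $k\eta\le C_Ek^{1/p}$. Since $p>1$, this bounds $k$, and Lemma 1 applies. ∎

Apply Theorem D to $\mathcal L=\{\frac13\,\xi\circ q:\|\xi\|\le1\}$. We obtain a separable Schur space $\Sigma$ and a $1$-Lipschitz map $\delta:M\to\Sigma$. Since $\|\int q\,d\mu\|=3N_{\mathcal L}(\mu)$, there is a bounded linear operator
$$Q:\Sigma\to U\qquad\text{with}\qquad Q\circ\delta=q.\tag{9}$$

### 6.4. Absorbing $V$

Interleaving coordinates within each $I_k$ gives a linear bijection $T:V\times V\to V$ with $[T(v,b)]^2=[v]^2+[b]^2$. Consider the system
$$G(w,s)=(b,s'),\qquad w=T(v,b).\tag{10}$$

Given $(v,s)$, the map $w\mapsto T(v,b(w,s))$ is a strict contraction by (8). Given $s'$, the map that sends $b$ to the second component of $T^{-1}w(b,s')$ is also a strict contraction by (8). Hence each of $(v,s)$ and $s'$ determines a unique solution of (10). We obtain a bijection
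$$h:M\to U,\qquad h(v,s)=s'.$$

Take two solutions of (10), and write $x=(w,s)$ as before. Coordinatewise in $E$,
$$[\Delta x]^2=[\Delta(v,s)]^2+[\Delta b]^2,\qquad[\Delta G]^2=[\Delta s']^2+[\Delta b]^2.$$
The first identity and (8) give $\|\Delta x\|\le2\|\Delta(v,s)\|+\varepsilon\|\Delta x\|$, so
$$\|\Delta x\|\le3\|\Delta(v,s)\|.\tag{11}$$
Subtracting the two identities gives
$$\big|[\Delta s']-[\Delta(v,s)]\big|\le\big|[\Delta G]^2-[\Delta x]^2\big|^{1/2}\le\frac{\big|[\Delta G]-[\Delta x]\big|}{2\sqrt\varepsilon}+\frac{\sqrt\varepsilon}2\big([\Delta G]+[\Delta x]\big).$$
By Lemma 6 and (11),
$$\big|\,\|\Delta h\|-\|\Delta(v,s)\|\,\big|\le12\sqrt\varepsilon\,\|\Delta(v,s)\|.\tag{12}$$

Put $K(v,s)=\delta(w,s)\in\Sigma$, where $w$ solves (10). By (9) and (11), $K$ is $3$-Lipschitz and
$$QK(v,s)=h(v,s)-s.$$
Following the absorption lemma of [O2], define
$$\Phi:\Sigma\oplus V\to\Sigma,\qquad\Phi(\sigma,v)=\sigma+K(v,Q\sigma).$$
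Then $Q\Phi(\sigma,v)=h(v,Q\sigma)$.

Given $\tau\in\Sigma$, a preimage must therefore be obtained by setting $(v,s)=h^{-1}(Q\tau)$ and $\sigma=\tau-K(v,s)$. This $\sigma$ satisfies $Q\sigma=s$, so $(\sigma,v)$ is indeed a preimage. Thus $\Phi$ is a bijection.

Finally, define equivalent norms
$$\|\sigma\|'=\|Q\sigma\|_U+\varepsilon\|\sigma\|_\Sigma,\qquad\|(\sigma,v)\|'=\|(v,Q\sigma)\|_M+\varepsilon\|\sigma\|_\Sigma.$$
The space $Y_\varepsilon=(\Sigma,\|\cdot\|')$ is a separable Schur space. The second norm extends the norms of $Y_\varepsilon$ and $V$, and both projections are contractive. By (12) and the bound on $K$,
$$\big|\,\|\Delta\Phi\|'-\|\Delta(\sigma,v)\|'\,\big|\le(12\sqrt\varepsilon+3\varepsilon)\,\|\Delta(\sigma,v)\|'.$$

Let $Y$ be the $\ell_1$-sum of the spaces $Y_{\varepsilon_n}$ along a sequence $\varepsilon_n\to0$. For a prescribed error, take $n$ large. Use the norm and the map just constructed on $Y_{\varepsilon_n}\oplus V$, and take the $\ell_1$-sum with the identity on the other summands. This proves Theorem A. ∎

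**Remark.** The norm on $Y\oplus V$ depends on $\varepsilon$, so we do not obtain one fixed pair at Lipschitz distance one, as [T] does. We also leave open whether a space containing $C[0,1]$ can be Lipschitz isomorphic to a Schur space. For that space, Theorem B gives only embeddings.
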